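\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sb}{\bar{\Sigma}}

\begin{document}
\title{Characteristic chords with distinct end points in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction, Notation, Results}

Let $M$ be a closed connected three--manifold with contact form $\lambda$ and contact structure $\xi=\ker\lambda$. The Reeb vector field $X$ spans the kernel of $d\lambda$ and satisfies $\lambda(X)=1$. We write $\phi^t$ for its flow. Let $\LL\subset M$ be a Legendrian knot, that is, a knot tangent to $\xi$. A characteristic chord of $\LL$ is a trajectory $x:[0,T]\to M$ of $X$, $T>0$, with both ends on $\LL$. We call it {\it open} if $x(0)\neq x(T)$. A chord which is not open is merely a closed orbit passing through $\LL$.

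The problem of finding chords goes back to V.I.~Arnold \cite{Arnold}. C.~Abbas \cite{Abbas} developed a filling by pseudoholomorphic strips for homologically trivial knots, and his statement of the problem asks for distinct end points. The existence of some chord was proved by K.~Mohnke \cite{Mohnke} for the tight three--sphere and by M.~Hutchings and C.~Taubes \cite{HT} for every $M$. In both proofs the chord may be closed. The existence of an open chord is known as the {\it strong Arnold chord conjecture}. D.~Cant \cite{Cant} proved it for boundaries of uniformly convex domains in $\R^4$, following work of J.~Kang \cite{Kang} and of Kang and J.~Zhang \cite{KZ}. It fails for some contact forms on $S^3$ \cite{Kang,Cant}. V.~Colin, U.~Hryniewicz and A.~Rechtman \cite{CHR} found infinitely many chords when the flow has a Birkhoff section, but their theorem allows all of these chords to be closed.

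In this paper we determine in which ways the strong conjecture can fail in dimension three. No convexity or genericity is assumed.

\begin{theorem}\label{main}
Let $\EE\subset\LL$ be the set of end points of open chords. If $\EE$ is finite, then at least one of the following holds:
\begin{enumerate}
\item There is $T>0$ such that $\phi^T(x)=x$ for all $x\in\LL$. Thus $\LL$ lies on an immersed torus of closed orbits.
\item The vector field $X$ has exactly two simple closed orbits.
\item Some map of a two--torus into $M$ has nonzero intersection number with $\LL$.
\end{enumerate}
If $\EE$ is empty and 2.\ holds, then $\LL$ has order two in $H_1(M;\Z)$.
\end{theorem}

A chord contains only finitely many points of $\LL$. So if $\EE$ is infinite, there are infinitely many geometrically distinct open chords. For the knots considered by Arnold and by Abbas we obtain the following.

\begin{corollary}
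Let $\LL$ be homologically trivial, and assume that no $\phi^T$, $T>0$, fixes $\LL$ pointwise. This is automatic if $\lambda$ is nondegenerate. Then $\LL$ has an open chord. If $X$ has more than two simple closed orbits, then $\LL$ has infinitely many geometrically distinct open chords.
\end{corollary}

{\bf Remarks:}\\
Each of the three cases occurs for a knot without any open chord:
\begin{itemize}
\item For 1., take the knot $\{(z,\bar z):|z|=1\}$ in the boundary of a suitable polydisk with rounded corners \cite{Cant}.
\item For 2., take the circle of real points of an irrational ellipsoid in ${\bf C}^2$ and divide by $\pm1$.
\item For 3., take a fibre of the unit cotangent bundle of a flat torus.
\end{itemize}
Cases 2.\ and 3.\ are impossible if $M$ is hyperbolic. They are also impossible for a fibre of the unit tangent bundle of a Riemannian two--sphere. Hence at any point of such a sphere, either all geodesics through the point are closed, or infinitely many geodesic loops at the point have a corner.

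The proof takes place on a global section of the flow. If $\EE$ is empty, the images of an arc of $\LL$ under the return map can cross only at periodic points, and at equal values of the parameter. Two such images therefore bound a chain of lunes. If many lunes are parallel, we construct the torus of case 3. Otherwise the chain has bounded complexity, and conservation of area forces it to collapse. This is carried out in sections \ref{intersections} and \ref{proof}.

Global sections are available in the literature under additional hypotheses, for instance for generic $\lambda$ \cite{CDHR,CM}. Since we need one for every $\lambda$, we construct it in sections \ref{linking} and \ref{sections}. The reduction of that problem to linking numbers with closed orbits is due to \cite{Schwartzman,CDHR}.

We now state the results which we take from other papers.

\begin{theorem}\label{onechord}
Every Legendrian knot in $M$ has a characteristic chord.
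\end{theorem}
{\bf Proof:} See \cite{HT}.\qed

An almost complex structure $J$ on $\R\times M$ is {\it admissible} if it is $\R$--invariant, $J\partial_s=X$, and $J$ restricts to a $d\lambda$--compatible complex structure on $\xi$. A {\it curve} is a $J$--holomorphic map from a finitely punctured closed Riemann surface, possibly disconnected. It is required to be nonconstant on each component and asymptotic to closed orbits at the punctures.

\begin{theorem}\label{curves}
There are numbers $c_k(\lambda)=O(\sqrt k)$ with $c_k(f\lambda)\le(\max f)\,c_k(\lambda)$ for positive functions $f$, and with the following property. If $\lambda$ is nondegenerate, $J$ is admissible and $A>c_k(\lambda)$, then through any $k$ points of $\R\times M$ there passes a curve whose positive ends have total period at most $A$.
\end{theorem}
{\bf Proof:} These are the elementary spectral invariants of \cite{Hu2}.\qed

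\begin{theorem}\label{twoorbits}
There are at least two simple closed orbits. If there are exactly two, then both are elliptic with irrational rotation number, $M$ is a sphere or a lens space, and the orbits are the cores of a Heegaard splitting of genus one.
\end{theorem}
{\bf Proof:} See \cite{CGH}, \cite{CGHHL} and \cite{HT09}.\qed

\begin{theorem}\label{arcs}
On a finitely punctured closed oriented surface of negative Euler characteristic, a family of essential simple arcs between punctures, with uniformly bounded pairwise geometric intersection numbers, contains only finitely many homotopy classes.
\end{theorem}
{\bf Proof:} See \cite{Prz}.\qed

\section{Linking numbers}\label{linking}

Let $K$ be a finite union of closed orbits. We replace each of them by the torus of rays in its normal bundle and obtain a compact manifold $M_K$. The vector field $X$ extends to $M_K$. On the boundary it generates the linearized flow.

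Near a simple closed orbit $P$ of period $T$ we use coordinates $(t,x)\in\R/T\Z\times\R^2$ with $P=\{x=0\}$. The rotation number $\theta\in\R$ is the mean number of turns of the linearized flow per period. We write $\lk$ for linking numbers in these coordinates, with the convention $\lk(P^m,P)=m\theta$ for the $m$--fold cover $P^m$.

Let $y\in H^1(M_K;\R)$. For a loop $\ell\subset M\setminus K$ we denote the usual pairing by $y(\ell)$. For $P\subset K$ we put
\[
y(P)=y(\mbox{longitude})+\theta\,y(\mbox{meridian}).
\]
Let $\PP$ be the compact convex set of invariant probability measures on $M$. Each $\mu\in\PP$ lifts to an invariant measure $\tilde\mu$ on $M_K$. We define $y(\mu)=\int\beta(X)\,d\tilde\mu$, where $\beta$ is a closed form representing $y$. This does not depend on the lift, because every invariant probability measure on the torus over $P$ gives the value $y(P)/T$. The function $\mu\mapsto y(\mu)$ is affine, and it is continuous since limits of lifts are lifts. It does not change when $K$ is enlarged and $y$ is pulled back.

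A {\it cycle} is a finite list $\sigma=(\pm Q_1,\ldots,\pm Q_n)$ of closed orbits, possibly multiply covered, whose signed sum vanishes in $H_1(M;\Z)$. A class $y$ is {\it dual} to $\sigma$ if it is given by intersection with a two--chain bounded by $\sigma$. Two such classes differ by an element of $H^1(M)$. Consider a tube around $P$ which contains some terms of $\sigma$ and misses the others. For loops $\ell$ in this tube, including $\ell=P$, we have
\begin{equation}\label{local}
y(\ell)=b\deg(\ell)+\sum\pm\lk(Q_i,\ell),
\end{equation}
where the sum is over the terms in the tube and $b$ is a constant. If the terms of $\sigma$ are moved slightly and the two--chain is extended by thin annuli, then $b$ stays the same.

\begin{lemma}\label{winding}
Let $X_n\to X$ in $C^1$ near $P$, where $P$ is a closed orbit of each $X_n$. Let $Q_n$ be closed orbits of $X_n$ converging to $P^m$. Then $\lk(Q_n,P)\to m\theta$.
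\end{lemma}
{\bf Proof:}\\
If $Q_n$ covers $P$, this is the continuity of the rotation number. Otherwise divide the $x$--component of $Q_n$ by its maximal modulus. A subsequence converges to a nonzero solution of the linearized equation with period $mT$. Such a solution makes exactly $m\theta$ turns.\qed

For $A>0$ we call a closed orbit {\it short} if its period is at most $A$. Let $N_A$ be the compact union of the short orbits, and let $U=M\setminus N_A$. Let $\OO_A$ be the space of cycles whose positive terms have total period at most $A$, and likewise the negative terms. Describing each term by an initial point and a period, we see that $\OO_A$ is compact and metrizable.

\begin{lemma}\label{family}
Every $\sigma_0\in\OO_A$ has a compact neighborhood on which dual classes $y_\sigma$ can be chosen so that the following holds with some constant $C$:
\begin{itemize}
\item The map $\sigma\mapsto y_\sigma(\ell)$ is continuous if $\ell$ is a short orbit or a loop in $U$.
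\item We have $|y_\sigma(\ell)|\le CT$ if $\ell$ is a short orbit of period $T$, or if $\ell:\R/T\Z\to U$ satisfies $|\dot\ell-X|\le\dist(\ell,N_A)$ pointwise.
\end{itemize}
\end{lemma}
{\bf Proof:}\\
Take disjoint tubes around the orbits underlying $\sigma_0$. Represent a class dual to $\sigma_0$ by a form $\beta_0$ which in each tube equals $b'\,dt+\frac{m}{2\pi}\,d\arg x$. Here $m$ is the signed multiplicity of the core in $\sigma_0$. A nearby cycle $\sigma$ consists of braids in these tubes, with strands $x=x_i(t)$ carrying signs $\epsilon_i$. In the inner half of each tube put
\[
\beta_\sigma=b'\,dt+\frac{1}{2\pi}\sum_i\epsilon_i\,d\arg(x-x_i(t)).
\]
In the outer half, this expression differs from $\beta_0$ by the differential of a $C^1$--small function. Cutting off that function gives a global closed form, whose class we call $y_\sigma$.

We have $|\beta_\sigma|\le C/\dist(\cdot,N_A)$. The strands are trajectories and $X$ is Lipschitz, so $x-x_i(t)$ changes at a rate $O(|x-x_i(t)|)$ along the flow. Hence $|\beta_\sigma(X)|\le C$, and the second assertion follows. The first is clear for loops in $U$. For short orbits it follows from (\ref{local}) and lemma \ref{winding}.\qed

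The next lemma is the positivity property behind the knot filtration of \cite{Hu1}.

\begin{lemma}\label{positivity}
Let $\lambda$ be nondegenerate and let $u$ be a curve. Let $y$ be the class defined by its projection to $M$, which is dual to the cycle of positive minus negative ends. Let $C$ be the union of the components of $u$ which do not cover a cylinder over a closed orbit. Then every simple closed orbit $P$ satisfies
\[
y(P)\ge\#\big(C\cap(\R\times P)\big).
\]
\end{lemma}
{\bf Proof:}\\
Covers of cylinders contribute nothing to $y$. Evaluating $y$ on the boundary of a thin tube around $P$ gives
\[
y(P)=C\cdot(\R\times P)+\sum_{+}(m\theta-\mbox{wind})+\sum_{-}(\mbox{wind}-m\theta).
\]
The sums run over the positive and negative ends of $C$ at covers $P^m$, and wind is the winding number of the end around $P$. Each intersection point counts positively. By the asymptotic winding bounds of \cite{HWZ}, $\mbox{wind}\le\lfloor m\theta\rfloor$ at a positive end and $\mbox{wind}\ge\lceil m\theta\rceil$ at a negative end.\qed

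\section{Existence of a global section}\label{sections}

\begin{theorem}\label{section-theorem}
There are a finite union $K$ of closed orbits and a fibration $M_K\to\R/\Z$ whose fibres are connected and transverse to $X$, also along the boundary. Moreover, $K$ may be taken to contain any given finite set of closed orbits.
\end{theorem}

We deduce the theorem from the following statement.

\begin{proposition}\label{detect}
For every $\mu\in\PP$ there are $K$ and $y\in H^1(M_K;\R)$ with $y(\mu)\neq0$.
\end{proposition}

{\bf Proof of theorem \ref{section-theorem}:}\\
The functions $\mu\mapsto y(\mu)$, for all $K$ and $y$, form a vector space of continuous affine functions on $\PP$. Suppose that none of them is strictly positive. By the Hahn--Banach theorem they are all annihilated by some probability measure on $\PP$. Its barycenter contradicts proposition \ref{detect}.

So some $y$ is positive on $\PP$, and it remains so if we enlarge $K$. We now argue as in \cite{Schwartzman}. Averaging a representative of $y$ over a long interval of time gives a closed form $\beta$ with $\beta(X)>0$ on $M_K$. After a small perturbation and a rescaling, $\beta$ represents a primitive integral class. It is then the differential of the required fibration.\qed

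The proof of the proposition needs one local fact. Let $\tau>0$ be smaller than every period of $X$. Each point of $M$ is the center of an arbitrarily narrow flow box $B=[-\tau/2,\tau/2]\times D$, where $D\subset{\bf C}$ is a closed disk, in which
\[
\lambda=dt+\tfrac12\,\mbox{Im}(\bar w\,dw).
\]
Over such a box we always let $J|_\xi$ be the lift of the complex structure of $D$. Then $w$ and $s-\frac14|w|^2+it$ are holomorphic coordinates. Put $W=(-1,1)\times\mbox{int}\,B$ and $V_c=W\cap\{w=c\}$, and let $B(r)$ be the part of $B$ where $|w|<r$.

\begin{lemma}\label{box}
For each $A$ there is $r>0$ with the following property. Let $C$ be a complex curve, closed in $W$, which passes through the origin and satisfies $\int_Cd\lambda\le A$ and $\int_Cds\wedge\lambda<\tau$. Then $C$ contains no $V_c$, and it meets every $V_c$ with $|c|<r$.
\end{lemma}
{\bf Proof:}\\
The first assertion holds because $\int_{V_c}ds\wedge\lambda=2\tau$. Suppose that such curves $C_n$ miss $V_{c_n}$, where $c_n\to0$. Their areas are bounded. By Bishop's theorem \cite{Bishop}, a subsequence converges to a complex curve $C$ through the origin with $\int_Cds\wedge\lambda\le\tau$. This curve does not contain $V_0$, so the origin is an isolated intersection of $C$ and $V_0$, of positive index. Hence $C_n$ meets $V_{c_n}$ for large $n$, a contradiction.\qed

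{\bf Proof of proposition \ref{detect}:}\\
Assume that $y(\mu)=0$ for all $K$ and $y$. By theorem \ref{curves} there are $k$ and an arbitrarily large $A$ such that
\[
A>2c_k(\lambda)\quad\mbox{and}\quad k\tau>2A.
\]
We distinguish two cases.
\begin{itemize}
\item {\it Case I:} $\mu(P)>0$ for some simple closed orbit $P$, of period $T$. We take $A\ge T$.
\item {\it Case II:} No closed orbit, and hence no trajectory, has positive measure. Then the support of $\mu$ contains points $z_1,\ldots,z_k$ on different trajectories. We choose disjoint boxes $B_i$ centered at these points, and a number $r$ as in lemma \ref{box} for all of them.
\end{itemize}

\underline{\bf First step: Replace $\mu$ by closed orbits of a nearby form.}

Let $\eta>0$. We construct a contact form $\lambda_\Gamma=f\lambda$ with $f<3/2$, and a finite combination $\Gamma=\sum t_j\ell_j$, $t_j>0$, of distinct simple closed orbits of $\lambda_\Gamma$, such that:
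\begin{enumerate}
\item[(a)] We have $f=1$ near $N_A$ and on the boxes $B_i$, and $\lambda_\Gamma$ has no closed orbit of period at most $A$ in $U$.
\item[(b)] We have $[\Gamma]=0$ in $H_1(M;\R)$, and $|y(\Gamma)|<\eta$ for every $y$ dual to a cycle in $\OO_A$.
\item[(c)] In case I the orbit $P$ has weight $t_P=\mu(P)/T$ in $\Gamma$. In case II the weighted number of passages of $\Gamma$ through $B_i(r)$ is $\mu(B_i(r))/\tau$.
\end{enumerate}

The set $U$ is invariant and contains no short orbit. Exhausting it by compact sets, we find a positive continuous function $\varepsilon\le\dist(\cdot,N_A)$ on $U$ with the following property. A vector field which equals $X$ outside a compact subset of $U$, and differs from $X$ by at most $\varepsilon$ on $U$, has no closed orbit of period at most $A$ in $U$.

Call an embedded loop $\ell\subset U$ a {\it pseudo--orbit} if $\lambda(\dot\ell)=1$, $|\dot\ell-X|\le\varepsilon/C_0$, and $\dot\ell=X$ near the boxes $B_i$. Here $C_0\ge1$ is a constant depending only on $(M,\lambda)$, chosen as follows. Given finitely many disjoint pseudo--orbits, take a function $g$ which vanishes on them and satisfies $dg|_\xi=-d\lambda(\dot\ell-X,\cdot)|_\xi$ along them. We make $g$ linear in the normal directions and cut it off in very thin tubes. The Reeb vector field of $\lambda/(1+g)$ then equals $\dot\ell$ along the loops. It differs from $X$ by at most a fixed multiple of $|g|+|dg|$, hence by at most $\varepsilon$ if $C_0$ is large. So this form satisfies (a).

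Next choose countably many open transverse disks $D_1,D_2,\ldots$ whose trajectories cover $U$. We take each to be the middle slice of a flow box in $U\setminus\bigcup B_i$. We also take it so small that a trajectory from the disk to its first return can be closed up inside this flow box to a pseudo--orbit. Let $U_n$ be the set of points whose trajectory meets $D_n$ but no earlier disk. By Poincar\'e recurrence, $\mu|_{U_n}$ is the suspension of a measure on $D_n$ which is invariant under the first return map. We also decompose $\mu|_{N_A}$ into simple short orbits. Together this gives a measure $\nu$ on a family of pseudo--orbits and short orbits with $\int|\ell|\,d\nu=1$, where $|\ell|$ is the return time or the period.

Let $y$ be dual to a cycle in $\OO_A$. A form representing $y$ is exact on the flow box around $D_n$. By invariance under the return map, the contributions of the closing paths integrate to zero. Hence
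\[
\int y(\ell)\,d\nu=y(\mu)=0 .
\]
The same argument for $y\in H^1(M;\R)$ gives $\int[\ell]\,d\nu=0$.

Cover $\OO_A$ by finitely many neighborhoods as in lemma \ref{family}, and let $\mathcal X$ be their disjoint union. Each of our loops defines a function $F_\ell(\sigma)=y_\sigma(\ell)$ in $C({\mathcal X})$, of norm $O(|\ell|)$. In case I let $n(\ell)$ be $1$ for $\ell=P$ and $0$ otherwise. In case II let $n(\ell)\in\R^k$ count the passages of $\ell$ through the sets $B_i(r)$. Then
\[
\ell\longmapsto|\ell|^{-1}\big(F_\ell,\,[\ell],\,n(\ell)\big)
\]
is a bounded map into a separable Banach space. Its mean for the probability measure $|\ell|\,d\nu$ is $(0,0,\int n\,d\nu)$, and this mean is a limit of finite convex combinations of values. The last two components can be matched exactly, because the mean of a bounded $\R^d$--valued map lies in the relative interior of the convex hull of its essential range. This gives $\Gamma$ with (b) and (c). The unaltered parts of different loops are disjoint, and a small perturbation of the closing paths makes the loops disjoint.

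In each case we will now find $y$, dual to a cycle in $\OO_A$, with $y(\Gamma)\ge\delta$, where $\delta>0$ does not depend on $\eta$. This contradicts (b).

\underline{\bf Second step: Case II.}

Choose nondegenerate forms $\lambda_n\to\lambda_\Gamma$ in $C^\infty$ which equal $\lambda$ on the boxes and have all $\ell_j$ as closed orbits. This is possible by the usual genericity argument, since every orbit leaves the boxes. By theorem \ref{curves} there is a curve $u_n$ for $\lambda_n$ through the points $(0,z_i)$ whose positive ends have total period at most $A$. Let $\sigma_n$ be its cycle of ends and $y_n$ its dual class.

By (a), a subsequence of $\sigma_n$ converges to some $\sigma\in\OO_A$. Let $y$ be dual to $\sigma$. Since $[\Gamma]=0$, we may compute $y_n(\Gamma)$ from a two--chain bounded by $\sigma$ together with thin annuli. Then (\ref{local}) and lemma \ref{winding} show that $y_n(\Gamma)\to y(\Gamma)$.

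Stokes' theorem gives $\int_{u_n}d\lambda_n\le A$ and
\[
\int_{u_n\cap\{|s|<1\}}ds\wedge\lambda_n\le2A<k\tau .
\]
So lemma \ref{box} applies in at least one box $B_i$. Every passage of $\Gamma$ through $B_i(r)$ then gives its own intersection point with a non--cylindrical component of $u_n$. By lemma \ref{positivity} and (c), $y_n(\Gamma)\ge\delta$ with $\delta=\min_i\mu(B_i(r))/\tau>0$.

\underline{\bf Third step: Case I.}

Here a curve through points of $P$ could just be the cylinder over $P$. We therefore put the points on a long cable of $P$. Fix a prime $q>A/T$ and an integer $p$, not divisible by $q$, with $|\theta-p/q|\le1/q$.

We can choose the coordinates near $P$ so that $\lambda=\alpha/(1+H)$, where $\alpha=dt+\frac12(x_1dx_2-x_2dx_1)$ and $H=G_0(t,x)+O(|x|^3)$ with $G_0$ quadratic in $x$. There is a smooth path $G_v$, $0\le v\le1$, of $T$--periodic quadratic Hamiltonians, ending at
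\[
G_1=\frac{\pi p}{qT}|x|^2,
\]
whose rotation numbers stay within $1/q$ of $\theta$. Indeed, the rotation number depends only on the time--$T$ map in the universal cover of $SL(2,\R)$. Every element there can be joined to a rotation without changing its rotation number. Such paths lift to the Hamiltonians, and the Hamiltonians with a given time--$T$ map form a connected set.

Let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a sequence $\rho_n\to0$ we modify $\lambda_\Gamma$ near $P$ by replacing $H$ with
\[
H_n=G_v+(1-v)(H-G_0),\qquad v=\psi\left(\frac{\log|x|}{\log\rho_n}\right).
\]
Nothing changes for $|x|\ge\rho_n$. For $|x|\le\rho_n^2$ the flow is a rigid rotation, and every orbit other than $P$ is a cable with period $qT>A$ and $p$ turns. Let $\gamma_n$ be one of these cables. Since $|dv|=O(1/(|x||\log\rho_n|))$, the new Reeb flow near $P$ satisfies
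\begin{equation}\label{slow}
\dot t=1+O(|x|^2),\qquad\dot x=X_{G_v}(t,x)+O\left(|x|^2+\frac{|x|}{|\log\rho_n|}\right).
\end{equation}
Here $X_{G_v}$ is the linear Hamiltonian vector field, with $v$ treated as a parameter.

Now perturb to a nondegenerate form $\lambda_n$ which still has $\gamma_n$ and all $\ell_j$ as closed orbits. We make the perturbation so small that (\ref{slow}) persists, that it tends to zero in $C^\infty$, and that the only orbits of period at most $A$ meeting $\{|x|\le\rho_n^2\}$ are covers of $P$.

Take a curve $u_n$ through $k$ points of $\R\times\gamma_n$ whose positive ends have total period at most $A$. As before, its cycles of ends subconverge to some $\sigma\in\OO_A$, and we write $y_n$ and $y$ for the dual classes. No component of $u_n$ covers $\R\times\gamma_n$, because $qT>A$. Let $\Gamma_n$ be obtained from $\Gamma$ by replacing $P$ with $\gamma_n/q$. It is homologous to zero, and lemma \ref{positivity} gives
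\[
y_n(\Gamma_n)\ge t_P\,k/q .
\]

It remains to compare $y_n(\Gamma_n)$ with $y(\Gamma)$. The loops other than $P$ are treated as in the second step. Let $Q_n$ be ends of $u_n$ converging to $P^m$. If $Q_n$ covers $P$, then $\lk(Q_n,\gamma_n)/q=mp/q$. Otherwise $Q_n$ lies outside the rigid zone, so $\lk(Q_n,\gamma_n)/q=\lk(Q_n,P)$. By (\ref{slow}), $|x|$ varies along $Q_n$ only by a bounded factor, so $v$ varies by $o(1)$. Rescaling as in lemma \ref{winding} produces a nonzero periodic solution for one of the Hamiltonians $G_v$. In both situations
\[
|\lk(Q_n,\gamma_n)/q-m\theta|\le m/q+o(1).
\]
The multiplicities $m$ add up to at most $2A/T$. By (\ref{local}) we conclude that
\[
y(\Gamma)\ge\frac{t_P}{q}\left(k-\frac{2A}{T}\right)=:\delta>0 .
\]
This completes the proof of the proposition.\qed

\section{Intersection properties}\label{intersections}

Fix a fibration as in theorem \ref{section-theorem}. Let $\Sigma$ be a fibre and $f$ its first return map. The infinite cyclic cover of $M_K$ is $\Sigma\times\R$, with vertical trajectories and with $(z,h+1)$ identified with $(f(z),h)$ in $M_K$. Collapsing each boundary circle of $\Sigma$ to a point gives a closed oriented surface $\Sb$. On it $f$ is an orientation preserving homeomorphism. It preserves the finite measure $d\lambda$, called area, which is positive on open sets.

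The knot $\LL$ is nowhere tangent to $X$, so it meets each closed orbit in a finite set. Let $\alpha$ be a closed arc of $\LL$ whose interior misses $K$. We allow $\alpha$ to be all of $\LL$, cut open at a point. Lift $\alpha$ to $M_K$ and then to $\Sigma\times\R$, and project the result to a path $a:\alpha\to\Sb$. The paths $f^ja$, $j\in\Z$, are the {\it sheets} of $\alpha$, and points of $\LL$ are called {\it parameters}. Our arguments rest on the following observation.
\begin{quote}
$(\star)$ If two sheets pass through the same point at the parameters $s$ and $s'$, then $s$ and $s'$ lie on the same trajectory. Hence $s=s'$, or $s,s'\in\EE$.
\end{quote}
Note also that the points $f^ja(s)$ are all distinct unless $s$ is periodic.

Below, $Z\subset\Sb$ is a finite invariant set containing the collapsed circles, and $S=\Sb\setminus Z$.

\begin{lemma}\label{wandering}
Let $|Z|\ge2$, and let $c\subset\Sb$ be a simple closed curve containing at most one point of $Z$. Then $f^jc\cap c\cap S\neq\emptyset$ for infinitely many $j$.
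\end{lemma}
{\bf Proof:}\\
Otherwise some power $g$ of $f$ fixes $Z$ pointwise, and the sets $g^jc\cap S$ are pairwise disjoint simple closed curves or proper arcs. Suppose that $c$ bounds a disk with interior in $S$. The iterates of this disk have equal areas, so they are not nested. They therefore have disjoint interiors, which is impossible.

If $c$ bounds no such disk, the iterates fall into finitely many isotopy classes. After passing to a power of $g$, they are all isotopic as oriented curves or arcs. They are then linearly ordered from left to right, and $g$ preserves the order. The annuli or strips between consecutive iterates have disjoint interiors and equal positive areas. This is again impossible.\qed

For the rest of this section we assume that $\EE$ is finite and that $X$ has at least three simple closed orbits. The first paragraph of the next proof follows an idea from \cite{CHR}.

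\begin{lemma}\label{subdivision}
We can choose $Z$ with $|Z|\ge3$, and divide $\LL$ into finitely many arcs, so that:
\begin{itemize}
\item every sheet is an embedded arc with distinct end points in $Z$ and interior in $S$;
\item every periodic point of $\EE$ is a division point.
\end{itemize}
\end{lemma}
{\bf Proof:}\\
Start with $Z$ consisting of the collapsed circles and the points of $\Sb$ on three closed orbits. We first show that $\LL$ contains a periodic point. If it does not, then it has an open chord by theorem \ref{onechord}. Identifying points of $\LL$ on the same trajectory gives a finite connected graph with first Betti number at least two. The union of the sheets is an injective image in $S$ of a $\Z$--cover of this graph, and $f$ acts as the deck transformation. This cover contains an embedded circle, which meets only finitely many of its translates. That contradicts lemma \ref{wandering}.

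Now divide $\LL$ at one periodic point, at all periodic points of $\EE$, and at all points on the orbits represented in $Z$. Add the orbits of the division points to $Z$. By $(\star)$, the interiors of the sheets lie in $S$, and each sheet $a$ has only finitely many pairs $s<s'$ with $a(s)=a(s')$.

If there is such a pair, take an innermost one. Then $c=a([s,s'])$ is a simple closed curve with at most one point in $Z$. If no parameter in $(s,s')$ were periodic, then $f^jc\cap c\cap S$ would be empty for all large $|j|$, by $(\star)$ and the finiteness of $\EE$. By lemma \ref{wandering}, some parameter in $(s,s')$ is therefore periodic. We make it a division point and add its orbit to $Z$. After finitely many steps no such pair is left.\qed

Fix one of these arcs $\alpha$ and a sheet $a$ of it. The points of $\EE$ in the interior of $\alpha$ are not periodic. Hence there is a power $g$ of $f$ which fixes $Z$ pointwise and satisfies
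\begin{equation}\label{same}
g^ia(s)=g^ja(s')\ \Longrightarrow\ s=s'\qquad\mbox{for all }i,j\in\Z,\ s,s'\in\alpha .
\end{equation}
Let $j\ge1$, and let $I$ be the closure of a component of $\{s:g^ja(s)\neq a(s)\}$. By (\ref{same}),
\[
c=a(I)\cup g^ja(I)
\]
is a simple closed curve. We call it a {\it lune} of $g^j$. Two lunes of $g^j$ meet only if their intervals have a common end point.

A lune is {\it regular} if $I$ lies in the interior of $\alpha$ and misses $\EE$. At most $|\EE|+2$ lunes of $g^j$ are not regular. By $(\star)$, a regular lune meets sheets of $\LL$ only at parameters in $I$.

A regular lune is {\it trivial} if it bounds a disk in $S$. The remaining parts of $a$ and $g^ja$ avoid the lune and end in $Z$, so they lie outside this disk. Hence the disks bounded by the trivial lunes of $g^j$ have disjoint interiors. All other lunes, regular or not, are called {\it nontrivial}.

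\begin{proposition}\label{torus}
Either case 3.\ of theorem \ref{main} holds, or there is a number $C$ such that every $g^j$ has at most $C$ nontrivial lunes.
\end{proposition}
{\bf Proof:}\\
There is a bound on the number of disjoint, pairwise non--isotopic simple closed curves in $S$. So if no $C$ exists, some $g^j$ has three disjoint regular nontrivial lunes $c_1,c_2,c_3$ which are isotopic in $S$. We order them so that their intervals satisfy $I_1<I_2<I_3$. Two of them bound an annulus $R\subset S$ with the third as a core curve. The arc $a$ starts and ends outside $R$, and it meets $c_i$ exactly over $I_i$. It must meet $\partial R$ both before and after the core. So the core is $c_2$, and $\partial R=c_1\cup c_3$. We orient $c_2$ so that $a\cdot c_2=1$.

Let $I\subset\alpha$ be the smallest interval containing $I_1$ and $I_3$. We need two facts.
\begin{enumerate}
\item[(i)] {\it Sheets of $\LL$ meet $R$ only at parameters in $I$.} Any other point of a sheet is joined to $Z$ along that sheet through parameters outside $I$, hence without meeting $\partial R$.
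\item[(ii)] {\it For every $i\in\Z$ the intersection number $f^ia\cdot c_2$ is $0$ or $1$.} Suppose that $f^ia$ meets $c_2$. Over $I_2$ it misses $\partial R$, so it lies in $R$. Before $I_2$ it can meet only $c_1$ among the three curves, and after $I_2$ only $c_3$. It starts and ends outside $R$. So it crosses $c_2$ from the side of $c_1$ to the side of $c_3$, as $a$ does.
\end{enumerate}

Write $g^j=f^N$, with $N>0$. The curve $f^Nc_2$ meets $c_2$, since $f^N$ fixes the corners of this lune, and it misses $\partial R$. It is not contractible in $S$, so it is a core of $R$. By (ii), $a\cdot f^Nc_2=f^{-N}a\cdot c_2$ is not $-1$. Hence $f^Nc_2$ and $c_2$ are homotopic in $R$ as oriented curves. The cylinder $c_2\times[0,N]\subset\Sigma\times\R$ and such a homotopy in $R\times\{0\}$ project to a map $\mathcal T$ of a torus into $M\setminus K$.

We compute ${\mathcal T}\cdot\LL$. After a homotopy of $\LL$ along trajectories, we may assume that the lift of $\alpha$ defining $a$ has height $\frac12$ over $I$. The other lifts of $I$ are then $f^{-i}a(I)\times\{i+\frac12\}$, $i\in\Z$. By (i), no lift of $\LL$ meets $R\times\{0\}$. By (ii),
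\[
\pm{\mathcal T}\cdot\LL=\sum_{i=0}^{N-1}f^{-i}a\cdot c_2\ge1 .
\]
So case 3.\ holds.\qed

\section{Proof of theorem \ref{main}}\label{proof}

Let $\EE$ be finite, and assume that cases 2.\ and 3.\ do not hold. By theorem \ref{twoorbits} there are at least three simple closed orbits, so section \ref{intersections} applies. We keep its notation, and let $C$ be the bound from proposition \ref{torus}. Since $|Z|\ge3$, we can fix $z_0\in Z$ different from the end points of $a$.

For $j\ge1$ let $a_j$ be the path which equals $g^ja$ over the intervals of the nontrivial lunes of $g^j$, and equals $a$ elsewhere. By (\ref{same}) it is embedded. Moving across the disks of the trivial lunes gives a homotopy from $g^ja$ to $a_j$ through proper arcs in $S$. There may be infinitely many such disks, but then their diameters tend to zero.

\underline{\bf First step: The homotopy class of $a$ is periodic.}

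The set $a\cap a_j$ consists of at most $C+1$ arcs or points. After a small isotopy of $a_j$, the two arcs meet at most $C+1$ times in $S$. So the geometric intersection number of $a$ and $g^ja$ is at most $C+1$. Applying powers of $g$, we get the same bound for any two arcs $g^ia$ and $g^ja$. These arcs are essential, because their end points are distinct. By theorem \ref{arcs}, two of them are homotopic. Hence there is a positive power $h$ of $g$ such that $ha$ is homotopic to $a$ with fixed end points in $\Sb\setminus\{z_0\}$.

\underline{\bf Second step: No area is swept out.}

Let $b$ be a subarc of $a$ whose end points are fixed by $h$, and assume that the loop $hb-b$ is homologous to zero in $\Sb$. The same is then true of $h^lb-b$ for all $l\ge1$. Let $w_l(z)$ be the intersection number of $h^lb-b$ with a path from $z_0$ to $z$. This function is defined almost everywhere on $\Sb$. We claim that
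\begin{equation}\label{zero}
\int_{\Sb}w_1\,d\lambda=0 .
\end{equation}

The loop $h^lb-b$ is a sum of lunes of $h^l$. The trivial ones bound disks with disjoint interiors which miss $z_0$, so together they contribute at most $1$ to $|w_l|$. The nontrivial ones, at most $C$ in number, have a sum homologous to zero. They divide $\Sb$ into at most $C+1$ regions. Their contribution to $w_l$ vanishes at $z_0$ and changes by at most $1$ between adjacent regions. Therefore
\[
|w_l|\le C+1\qquad\mbox{for all }l .
\]
On the other hand, $h$ fixes $z_0$, so $w_l=\sum_{i=0}^{l-1}w_1\circ h^{-i}$. Since $h$ preserves area, $\int w_l\,d\lambda=l\int w_1\,d\lambda$. Letting $l\to\infty$ proves (\ref{zero}).

\underline{\bf Third step: The knot is fixed by the flow.}

Suppose that $h$ does not fix $a$ pointwise. The universal cover of $\Sb\setminus\{z_0\}$ is a plane. By the first step, $a$ and $ha$ have lifts to it with the same end points. These lifts are embedded, and by (\ref{same}) they meet only at equal parameters. Over the closure of a component of the set where they differ, they form a Jordan curve. It bounds a compact disk $\Delta$.

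Let $b$ be the corresponding subarc of $a$. Its end points are fixed by $h$, and $hb-b$ bounds the projection of $\Delta$, which misses $z_0$. Up to a global sign, $w_1(z)$ is the number of preimages of $z$ in $\Delta$. So $\int w_1\,d\lambda\neq0$, contradicting (\ref{zero}).

Hence $h$ fixes $a$ pointwise. On the interior of $\alpha$, the return time of $h$ is a smooth positive function $T(s)$ with $\phi^{T(s)}(s)=s$. Differentiating this equation and applying $\lambda$, which is invariant under the flow, gives $T'(s)=0$. By continuity, one map $\phi^T$ fixes all of $\alpha$. The same holds for each arc of the subdivision. Adjacent arcs have a point in common, so their times are commensurable. A common multiple of these times gives case 1.

The last assertion of the theorem is proposition \ref{ordertwo} below.\qed

\begin{appendix}
\section{Flows with two closed orbits}

\begin{proposition}\label{ordertwo}
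Assume that $X$ has exactly two simple closed orbits $P_0,P_1$, and that $\LL$ has no open chord. Then $\LL$ has order two in $H_1(M;\Z)$.
\end{proposition}
{\bf Proof:}\\
Take $K=P_0\cup P_1$ in theorem \ref{section-theorem}. By theorem \ref{twoorbits}, $M_K$ is diffeomorphic to $T^2\times[0,1]$, so $\Sigma$ is an annulus. Put $H=H_1(M_K;\Z)\cong\Z^2$. Then $H_1(M;\Z)=H/\langle m_0,m_1\rangle$, where the meridians $m_0,m_1$ are linearly independent.

The knot meets each $P_i$ at most once, and by theorem \ref{onechord} it meets at least one of them. If it met only one, a sheet would be a simple closed curve in $\Sb$ contradicting lemma \ref{wandering}. So $\LL$ lifts to two arcs $\ell,\ell'$ which join the two boundary tori of $M_K$. On each of these tori, their end points are antipodal normal rays.

The space of trajectories in the universal cover of $M_K$ is a strip $\R\times[0,1]$, on which $H$ acts. The half turn along $m_i$ commutes with the linearized flow and with $H$. It induces a homeomorphism $\sigma_i$ of the $i$--th boundary line with $\sigma_i^2=m_i$. The translation number is a homomorphism $\eta_i$ from the group generated by $H$ and $\sigma_i$ to $\R$. We normalize it to be $1$ on the deck transformation of the annulus. It is injective on $H$, because the rotation number of $P_i$ is irrational. In particular $\eta_i(H)$ is dense.

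Lift $\ell$ to the universal cover, with end points $A_0$ and $A_1$. Lift $\ell'$ so that it starts at $\sigma_0A_0$. It then ends at $v\sigma_1A_1$ for some $v\in H$, and $\LL$ represents $\pm v$ in $H_1(M;\Z)$.

There are no open chords and no closed orbits outside $K$. So all $H$--translates of these two lifts project to embedded arcs across the strip with disjoint interiors. Their end points on the two boundary lines therefore come in the same weak order. Comparing the translates of $\ell$ with each other shows that $\eta_0=\eta_1=:\eta$ on $H$. Comparing the translate of $\ell$ by $w\in H$ with $\ell'$ shows that
\[
\eta(w)<\tfrac12\eta(m_0)\ \Longrightarrow\ \eta(w)\le\eta(v)+\tfrac12\eta(m_1),
\]
and likewise with both inequalities reversed. By density, $\eta(m_0)=2\eta(v)+\eta(m_1)$. By injectivity, $2v=m_0-m_1$. As $m_0$ and $m_1$ are independent, $v$ does not lie in $\langle m_0,m_1\rangle$, while $2v$ does.\qed
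\end{appendix}

\end{document}
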